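# Split covers, class field towers, and the fundamental group of $\mathbb Z[x,1/f]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the complement of finitely many sections in the projective line over $\mathbb Z$ can have infinite étale fundamental group. This happens whenever the sections are given by a subset of $\{1,\dots,m\}$ with at least $50m/\sqrt{\log m}$ elements. More generally, for every prime $\ell$ we construct a regular Galois extension of $\mathbb Q(x)$ with infinite pro-$\ell$ Galois group which has finitely many branch points and is unramified along every fiber of $\mathbb P^1_{\mathbb Z}$. By specialization we obtain infinitely many linearly disjoint infinite unramified towers over real quadratic fields, all with the same Galois group.

## 1. Introduction

Let $f\in\mathbb Z[x]$ be monic, separable and nonconstant, and let $U_f$ be the complement of its zero locus in $\mathbb P^1_{\mathbb Z}$. Then $U_f$ is smooth and surjective over $\mathbb Z$, and it contains the section $\infty$. By Minkowski's theorem, every finite étale cover of $U_f$ splits completely along this section. Thus, although the geometric fundamental group of $U_f$ is free, very few geometric covers extend over $\mathbb Z$. The class field tower problem for these schemes asks whether $\pi_1(U_f)$ can be infinite.

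The known results point towards finiteness. By Katz and Lang [KL81], every open subgroup of $\pi_1(U_f)$ has finite abelianization. The complement of $0,1,\infty$ in $\mathbb P^1_{\mathbb Z}$ is simply connected (T. Saito; see Ihara [Iha94]). Bost [Bos99] and Bost and Charles [BC22] have given potential-theoretic criteria for the fundamental group of an arithmetic surface to be trivial or finite. For rings of integers, on the other hand, Golod and Shafarevich [GS64] showed that unramified towers can be infinite.

In this paper we show that $\pi_1(U_f)$ is infinite when the roots of $f$ occur in many $\ell$-adically close pairs and their differences involve few primes. We state the results in §1.1 and §1.2, sketch the proof in §1.3, and discuss related work in §1.4.

### 1.1. The main results

For a finite set $T\subset\mathbb Z$, write $U_T$ for $U_f$ with $f=\prod_{t\in T}(x-t)$.

**Theorem 1.1.1** (see §4.2). *Let $m\ge2$, and let $T\subset\{1,\dots,m\}$ satisfy $|T|\ge 50m/\sqrt{\log m}$. Then $\pi_1(U_T)$ has an infinite pro-$2$ quotient.*

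In particular, for large $m$ the ring $\mathbb Z[x,\,1/(x-1)(x-2)\cdots(x-m)]$ has connected finite étale extensions of unbounded degree. If we allow irrational roots, then $2$ can be replaced by any prime.

**Theorem 1.1.2** (see §4.3). *For every prime $\ell$ there is a monic separable $f\in\mathbb Z[x]$, split over $\mathbb Q(\zeta_\ell)$, such that $\pi_1(U_f)$ has an infinite pro-$\ell$ quotient $G$. The inertia subgroups of $G$ above the roots of $f$ have order $\ell$.*

Both statements follow from a numerical criterion, Theorem 4.1.2.

### 1.2. Applications

It is well known that $\mathbb Z_\ell$ is not the Galois group of a regular extension of $\mathbb Q(x)$. Passing to function fields in Theorem 1.1.2 shows that other infinite pro-$\ell$ groups are, even with finite ramification.

**Corollary 1.2.1.** *For every prime $\ell$ there is a regular Galois extension of $\mathbb Q(x)$ with infinite pro-$\ell$ Galois group which has finitely many branch points and is unramified at the Gauss valuation of every prime number.*

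Because there is no vertical ramification, the ramification of the specializations is easy to control.

**Theorem 1.2.2** (see §5). *There are an infinite pro-$2$ group $G$, a subgroup $G_0$ of index $2$, and linearly disjoint Galois extensions $L_1,L_2,\dots$ of $\mathbb Q$ with group $G$, such that each $L_j$ is totally real and everywhere unramified over the quadratic field $L_j^{G_0}$.*

### 1.3. Summary of the paper and sketch of the argument

Take $\ell=2$, and suppose that $f$ has $2n$ integer roots. Let $\Pi$ be the geometric pro-$2$ fundamental group of $U_f$, based at $\infty$. A quotient of $\Pi$ must meet two requirements in order to define a cover of $U_f$.

- **It must be Galois invariant.** In §2 we show that the Galois group acts on $\Pi$ through a group with about $s$ generators, where $s$ is the number of primes dividing the discriminant of $f$. Invariance therefore costs about $2ns$ relations. It also rules out vertical ramification at every odd prime.
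- **It must be unramified along the fiber at $2$.** In §3 we suppose that the roots form $n$ pairs, each lying in its own small $2$-adic disc. Patching then gives a surjection from $\Pi$ onto a free product of $n$ groups of order $2$, and the corresponding covers are trivial outside the discs.

Imposing both requirements leaves a group with $n$ generators and about $2ns$ relations. By Golod–Shafarevich it is infinite once $s$ is less than about $n/8$. If the roots lie in an interval of length $O(n)$, then $s=O(n/\log n)$. This is carried out in §4.

### 1.4. Further directions and related work

Some hypothesis on the spread of the roots is necessary, as the following standard argument shows (compare [Iha94, Bos99]). Suppose that the roots of $f$ lie in a real interval $I$ of length less than $4$. A regular function on a connected finite étale cover of $U_f$ expands, along a lift of $\infty$, as an element of $\mathbb Z[[1/x]]$. This series extends holomorphically to $\mathbb P^1(\mathbb C)-I$. Since $I$ has capacity less than $1$, the series is rational by Pólya's theorem [Pól28]. Hence $\pi_1(U_f)$ is trivial.

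Our bounds are very far from this threshold: Theorem 1.1.1 is vacuous unless $\log m\ge2500$.

**Question 1.4.1.** *What is the smallest size of a set $T$ for which $\pi_1(U_T)$ is infinite?*

We now record the origins of the ingredients.

- Infinite towers of curves with a completely split point are familiar over finite fields, where Serre [Ser83] obtained them from the Golod–Shafarevich inequality. Frey, Kani and Völklein [FKV99] studied such towers over general fields. Their *rational geometric fundamental group* is the coinvariant quotient used in §2.1.
- The properties of the Galois action used in §2.3 are classical. They underlie the work of Anderson and Ihara [AI88].
- The construction in §3.2 is Harbater's patching [Har87], in the rigid analytic form of [Liu95]. Its use for paired branch points is due to Pop [Pop94].

### 1.5. Notations and conventions

Throughout, $\ell$ is a prime.

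- $K=\mathbb Q(\zeta_\ell)$, with ring of integers $\mathcal O$ and degree $e=\ell-1$. We put $h=\dim_{\mathbb F_\ell}\mathrm{Cl}(K)[\ell]$.
- $K_\lambda$ is the completion of $K$ at its unique prime above $\ell$, with absolute value $|\cdot|_\lambda$. We fix an embedding $\overline{\mathbb Q}\subset\overline{K_\lambda}$.
- $G_F$ is the absolute Galois group of a field $F$.
- $v_p$ is the Gauss valuation of $\mathbb Q(x)$ attached to a prime $p$.
- For a pro-$\ell$ group $G$, we put $d(G)=\dim H^1(G,\mathbb F_\ell)$ and $r(G)=\dim H^2(G,\mathbb F_\ell)$. Generators and relations are meant topologically.

## 2. Split covers

In this section we describe the covers of $U_f$ which split over $\infty$, and we bound the number of conditions needed to obtain one.

### 2.1. Descent

Let $\Delta=\pi_1(U_{f,\overline{\mathbb Q}},\infty)$. This group is unchanged if $\overline{\mathbb Q}$ is replaced by a larger algebraically closed field. For $F=\mathbb Q$ or $K_\lambda$, the point $\infty$ gives a decomposition
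$$\pi_1(U_{f,F},\infty)=\Delta\rtimes G_F.$$

**Definition 2.1.1.** Let $H$ be a finite group. A *split $H$-cover* over $F$ is a geometrically connected finite étale Galois cover $Y\to U_{f,F}$ with group $H$, together with an $F$-point above $\infty$.

A split $H$-cover corresponds to a surjection $\Delta\rtimes G_F\to H$ which is trivial on $G_F$. Equivalently, it corresponds to a surjection $\varphi:\Delta\to H$ with $\varphi\circ\sigma=\varphi$ for all $\sigma\in G_F$. In particular, a split cover is determined by $\varphi$.

### 2.2. Vertical ramification

**Proposition 2.2.1.** *Let $H$ be a finite $\ell$-group, and let $Y$ be a split $H$-cover over $\mathbb Q$ with function field $E$.*

*(a) For every prime $p\ne\ell$, the valuation $v_p$ is unramified in $E$.*

*(b) If $v_\ell$ is also unramified in $E$, then the normalization of $U_f$ in $E$ is finite étale over $U_f$.*

*Proof.* Let $\Lambda$ be the ring of Witt vectors of $\overline{\mathbb F}_p$, and let $R=\Lambda[[z]]$ with $z=1/x$. Since $f$ is monic, there is a natural map $\operatorname{Spec}R\to U_f$. The pullback of $Y$ to $R[1/p]$ is a torsor under a group of order prime to $p$. By Abhyankar's lemma [SGA1, XIII, §5], each of its components is the spectrum of $R[1/p][p^{1/j}]$ for some $j$.

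The fiber of such a component at $z=0$ is a field of degree $j$ over $\Lambda[1/p]$. The fiber of $Y$ at $\infty$ is split, so $j=1$. Thus $E$ embeds over $\mathbb Q(x)$ in the fraction field of $R_{(p)}$. This is a discrete valuation ring which induces $v_p$ and has uniformizer $p$. So $v_p$ has ramification index $1$ in $E$. The residue extensions are separable because $p\nmid|H|$. This proves (a).

Part (b) follows from purity of the branch locus [SGA1, X, §3], since $U_f$ is regular. ∎

### 2.3. Generators for the Galois action

Let $\Pi$ be the maximal pro-$\ell$ quotient of $\Delta$. It is free pro-$\ell$ of rank $\deg f-1$. Let $S$ be the set of primes dividing $\ell\cdot\operatorname{disc}(f)$, and put
$$\delta=e(|S|+1)+h+1.$$

**Proposition 2.3.1.** *If $f$ splits over $K$, then the image of $G_{\mathbb Q}$ in $\operatorname{Aut}(\Pi)$ is generated by $\delta$ elements.*

*Proof.* Let $M$ be the multiplicative group generated by the functions $(x-\alpha)/(x-\beta)$, where $\alpha,\beta$ are roots of $f$. By Kummer theory, the Frattini quotient of $\Pi$ is the Galois module $\operatorname{Hom}(M,\mu_\ell)$. The group $G_K$ acts trivially on this module. The automorphisms of a finitely generated pro-$\ell$ group which act trivially on its Frattini quotient form a pro-$\ell$ group. Hence the image of $G_K$ in $\operatorname{Aut}(\Pi)$ is pro-$\ell$.

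Let $p\notin S$. The zero locus of $f$ is étale over $\mathbb Z_p^{\mathrm{ur}}$. By Grothendieck's specialization theorem [SGA1, XIII, §2], $\Pi$ maps isomorphically onto the maximal pro-$\ell$ quotient of $\pi_1(U_f\otimes\mathbb Z_p^{\mathrm{ur}})$. The inertia group at $p$, embedded by the section $\infty$, maps trivially to this quotient, because the section extends over $\mathbb Z_p^{\mathrm{ur}}$. So inertia at $p$ acts trivially on $\Pi$.

Thus the image of $G_K$ is the Galois group of a pro-$\ell$ extension of $K$ unramified at the finite places outside $S$. By Kummer theory, its number of generators is at most
$$\dim_{\mathbb F_\ell}\bigl(\mathcal O[1/S]^\times\otimes\mathbb F_\ell\bigr)+\dim_{\mathbb F_\ell}\mathrm{Cl}(\mathcal O[1/S])[\ell]\ \le\ e+e|S|+h.$$
Since $\operatorname{Gal}(K/\mathbb Q)$ is cyclic, one more generator suffices for $G_{\mathbb Q}$. ∎

## 3. Covers which are trivial along the fiber at $\ell$

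In this section we construct a large quotient of $\Pi$ for which the hypothesis of Proposition 2.2.1(b) is automatic.

### 3.1. Paired configurations

**Definition 3.1.1.** A *paired configuration* of size $n\geq1$ consists of an integer $k\ge0$, a set $A\subset\mathcal O$ with $n$ elements, and a map $A\to\mathcal O$, $a\mapsto a'$, such that:

1. $\operatorname{Gal}(K/\mathbb Q)$ preserves $A$, acts freely on it, and commutes with $a\mapsto a'$;
2. the elements of $A$ are pairwise incongruent modulo $\ell^k\mathcal O$;
3. $a'\ne a$ and $a'\equiv a \pmod{\ell^{k+3}\mathcal O}$ for every $a\in A$.

The $2n$ elements $a,a'$ are distinct. We attach to the configuration
$$f=\prod_{a\in A}(x-a)(x-a')\in\mathbb Z[x],\qquad u_a=\frac{x-a'}{x-a},$$
and we define $\Pi$, $S$ and $\delta$ using this $f$. Let $W$ be the pro-$\ell$ group with generators $w_a$, for $a\in A$, and relations $w_a^\ell=1$.

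### 3.2. Patching

**Proposition 3.2.1.** *There is a surjection $\psi:\Pi\to W$ with the following properties.*

*(a) The inertia groups above $a$ and $a'$ map onto conjugates of $\langle w_a\rangle$.*

*(b) The composite $\Pi\to W^{\mathrm{ab}}\cong\mu_\ell^A$ is given by the Kummer characters of the $u_a$.*

*(c) Let $Y$ be a split $H$-cover over $\mathbb Q$ whose surjection $\Delta\to H$ factors through $\psi$. Then $v_\ell$ splits completely in the function field of $Y$.*

*Proof.* We work in the rigid analytic projective line over $K_\lambda$. Put $\rho=|\ell^k|_\lambda$, and define
$$D_a=\{|x-a|_\lambda\le\rho\},\qquad C_a=\{|x-a|_\lambda=\rho\},\qquad V=\bigcap_{a\in A}\{|x-a|_\lambda\ge\rho\}.$$
By Definition 3.1.1(2), the discs $D_a$ are pairwise disjoint. The affinoid $V$ is geometrically connected and contains $\infty$. Together, $V$ and the $D_a$ form an admissible covering, and $V\cap D_a=C_a$.

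On $\{|x-a|_\lambda\ge\rho\}$, Definition 3.1.1(3) gives
$$|u_a-1|_\lambda\le|\ell|_\lambda^3<|\ell|_\lambda^{\ell/(\ell-1)}.$$
So the binomial series defines an $\ell$th root of $u_a$ there. Let $Z_a\to D_a$ be the restriction to $D_a$ of the smooth projective curve $y^\ell=u_a$, with $w_a$ acting by $y\mapsto\zeta_\ell y$. It is totally ramified over $a$ and $a'$, hence geometrically connected. The binomial root trivializes it over $C_a$.

Let $H$ be a finite quotient of $W$ through which $W\to W^{\mathrm{ab}}$ factors. Over $V$, take the trivial cover $H\times V$. Over $D_a$, take the $H$-cover induced from the $\langle w_a\rangle$-cover $Z_a$. Glue these along the $C_a$ using the trivializations above. By rigid GAGA [FvdP04], the result is the analytification of a finite $H$-cover $Y_H\to\mathbb P^1_{K_\lambda}$. It is étale over $U_{f,K_\lambda}$ and has the rational point $(1,\infty)$.

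For $g\in H$, the sheets $\{g\}\times V$ and $\{gw_a\}\times V$ meet the same copy of $Z_a$. Since the $w_a$ generate $H$, the curve $Y_H$ is geometrically connected. It therefore defines a split $H$-cover over $K_\lambda$. The construction is compatible with quotients of $H$. In the limit we obtain a surjection $\psi:\Pi\to W$, which satisfies (a).

The quotient of $Y_H$ given by the $a$th coordinate of $W^{\mathrm{ab}}$ is $Z_a$ over $D_a$, and it is trivial over $V$ and the other discs. The binomial root of $u_a$ converges on $V$ and on these other discs, so the quotient is the curve $y^\ell=u_a$. This proves (b).

For (c), let $L$ be the completion of $K_\lambda(x)$ for the Gauss norm. The tautological point $x\in\mathbb P^1(L)$ satisfies $|x-a|_\lambda=1\ge\rho$ for every $a$, so it lies in $V(L)$. By §2.1, $Y_{K_\lambda}$ is a quotient of one of the covers just constructed, so it is trivial over $V$. Hence the function field $E$ of $Y$ embeds in $L$ over $\mathbb Q(x)$.

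Now $L$ has degree $\ell-1$ over the completion of $\mathbb Q(x)$ at $v_\ell$. So the local degree of $E$ at $v_\ell$ divides both $\ell-1$ and $|H|$. It is therefore $1$. ∎

## 4. Infinite towers

In this section we combine the two constructions and prove the theorems of §1.1.

### 4.1. The main criterion

**Theorem 4.1.1** (Golod–Shafarevich [GS64], as sharpened by Gaschütz and Vinberg; see [NSW08, §3.9]). *A nontrivial finite $\ell$-group $G$ satisfies $r(G)>d(G)^2/4$.*

**Theorem 4.1.2.** *Suppose that a paired configuration of size $n$ satisfies*
$$n\ge4e^2(2\delta+1).$$
*Then $\pi_1(U_f)$ has an infinite pro-$\ell$ quotient $G$, onto which $\Delta$ surjects. The inertia subgroups of $G$ above the roots of $f$ have order $\ell$. If $\ell=2$, the Frattini quotient of $G$ corresponds to the field $\mathbb Q(x)(\sqrt{u_a}:a\in A)$.*

*Proof.* Choose generators $y_1,\dots,y_{2n-1}$ of $\Pi$. By Proposition 2.3.1, choose generators $\sigma_1,\dots,\sigma_\delta$ of the image of $G_{\mathbb Q}$ in $\operatorname{Aut}(\Pi)$. Let $G$ be the quotient of $W$ by the relations
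$$\psi(\sigma_jy_i)=\psi(y_i)\qquad(1\le i\le2n-1,\ \ 1\le j\le\delta),$$
and let $\varphi:\Pi\to G$ be the resulting surjection. The automorphisms $\sigma$ of $\Pi$ with $\varphi\circ\sigma=\varphi$ form a closed subgroup, which contains every $\sigma_j$. Hence $\varphi$ is $G_{\mathbb Q}$-invariant. Conversely, every $G_{\mathbb Q}$-invariant homomorphism which factors through $\psi$ also factors through $\varphi$.

By §2.1, the finite quotients of $G$ define a compatible system of split covers over $\mathbb Q$. By Propositions 3.2.1(c) and 2.2.1, they extend to finite étale covers of $U_f$. Thus $G$ is a quotient of $\pi_1(U_f)$.

The presentation of $G$ gives
$$r(G)\le n+(2n-1)\delta\le n(2\delta+1).$$
To bound $d(G)$ from below, note that $G_{\mathbb Q}$ permutes the functions $u_a$. By Proposition 3.2.1(b), the surjection $\Pi\to\mu_\ell^A$ is equivariant for the natural Galois action. Since $\operatorname{Gal}(K/\mathbb Q)$ acts freely on $A$, the module $\mu_\ell^A$ is free of rank $n/e$ over $\mathbb F_\ell[\operatorname{Gal}(K/\mathbb Q)]$. Its group of coinvariants has dimension $n/e$ and is a quotient of $G$. Hence
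$$\frac{d(G)^2}{4}\ge\frac{n^2}{4e^2}\ge n(2\delta+1)\ge r(G),$$
and $G$ is infinite by Theorem 4.1.1.

Each $w_a$ has nonzero image in the coinvariants, so the statement about inertia follows from Proposition 3.2.1(a). If $\ell=2$, the coinvariants are all of $W^{\mathrm{ab}}$, which is therefore the Frattini quotient of $G$. The covers $y^2=u_a$ are split over $\mathbb Q$ because $u_a(\infty)=1$. This gives the last statement. ∎

For $\ell=2$ we have $e=1$ and $\delta=|S|+2$, so the hypothesis reads
$$n\ge8|S|+20.\tag{1}$$

### 4.2. Dense sets of sections

*Proof of Theorem 1.1.1.* Put $\tau=|T|$. Since $\tau\le m$, the hypothesis forces $\log m\ge2500$, and then $\tau\ge32$. Choose $k\ge0$ with $\tau/32<2^k\le\tau/16$.

Call $a\in T$ *paired* if some other element of $T$ is congruent to it modulo $2^{k+3}$. At most $2^{k+3}\le\tau/2$ elements are not paired. A residue class modulo $2^k$ contains at most $2m/2^k$ elements of $\{1,\dots,m\}$. So the number $n$ of classes modulo $2^k$ which contain a paired element satisfies
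$$n\ge\frac{\tau}{2}\cdot\frac{2^k}{2m}>\frac{\tau^2}{128m}>\frac{19m}{\log m}.$$
In each of these classes choose a paired element $a$, and an element $a'\ne a$ of $T$ congruent to it modulo $2^{k+3}$. This is a paired configuration of size $n$.

Every prime in $S$ is at most $m$. The number of such primes is less than $1.26\,m/\log m$ [RS62]. Hence
$$8|S|+20<\frac{10.1\,m}{\log m}+20<n,$$
so (1) holds and Theorem 4.1.2 applies. Finally, $U_T$ is a dense open subscheme of the normal connected scheme $U_f$, so $\pi_1(U_T)$ surjects onto $\pi_1(U_f)$. ∎

### 4.3. Arbitrary primes

*Proof of Theorem 1.1.2.* Let $N=\ell^k$. Let $A$ be the set of $a\in\mathcal O$ which generate $K$ and all of whose complex conjugates have absolute value less than $N/2$. Put $a'=a+\ell^3N$.

A difference of two distinct elements of $A$ has norm less than $N^e$ in absolute value, so it is not divisible by $N$. The other conditions of Definition 3.1.1 are clear, so we have a paired configuration.

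By counting lattice points, its size satisfies $n\sim cN^e$ as $k\to\infty$, for some $c>0$ depending only on $\ell$. Indeed, the proper subfields of $K$ account for only $O(N^{e/2})$ points.

A difference of two roots of $f$ has norm less than $(\ell^3+1)^eN^e$ in absolute value. Every prime in $S$ is below this bound. Chebyshev's estimate gives $|S|=O(N^e/\log N)$, so $\delta=o(n)$. Theorem 4.1.2 therefore applies for all large $k$. ∎

Corollary 1.2.1 follows by taking the union of the function fields of the covers in the tower. This extension is regular because $\Delta$ surjects onto $G$.

## 5. Applications to unramified towers of number fields

*Proof of Theorem 1.2.2.* Take $\ell=2$, and let $f$ and $G$ be as in Theorem 4.1.2. Modulo squares we have $f=\prod_au_a$. So $\sqrt f$ defines a character $\chi:G\to\{\pm1\}$, which is injective on every inertia subgroup above a root of $f$. Let $G_0=\ker\chi$.

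A point $t\in\mathbb Q$ with $f(t)\ne0$ gives a homomorphism $\rho_t:G_{\mathbb Q}\to G$, well defined up to conjugacy. Call $t$ *admissible* if it exceeds every root of $f$ and every prime of $S$ divides its denominator. We claim that for admissible $t$, the field cut out by $\rho_t$ is totally real and everywhere unramified over $\mathbb Q(\sqrt{f(t)})$.

- **The real place.** The points $t$ and $\infty$ lie in the same component of $U_f(\mathbb R)$, and the tower splits over $\infty$. So $\rho_t$ kills complex conjugation.
- **Primes $p$ with $t\in U_f(\mathbb Z_p)$.** These include all primes of $S$. Here $\rho_t$ is unramified, since the tower is étale over $U_f$.
- **The remaining primes.** Here $p\notin S$, and $t$ is congruent modulo $p$ to exactly one root $\alpha$ of $f$. Let $\Lambda$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. By Abhyankar's lemma, the monodromy group of the tower over $\Lambda[[x-\alpha]][1/(x-\alpha)]$ is an inertia subgroup above $\alpha$. The point $t\in U_f(\Lambda[1/p])$ factors through the spectrum of this ring. So $\rho_t$ maps inertia at $p$ into a subgroup on which $\chi$ is injective.

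This proves the claim.

We now choose admissible points $t_1,t_2,\dots$ inductively. At step $j$, choose distinct primes $p_a\notin S$, for $a\in A$, at which all the numbers $u_b(t_i)$ with $b\in A$ and $i<j$ are units. By weak approximation there is an admissible $t_j$ with $\operatorname{ord}_{p_a}(t_j-a)=1$ for every $a$. Since the roots of $f$ are distinct modulo $p_a$, we have
$$\operatorname{ord}_{p_a}u_a(t_j)=-1,\qquad\operatorname{ord}_{p_a}u_b(t_j)=0\quad(b\ne a).$$
So the numbers $u_a(t_i)$, for $a\in A$ and $i\le j$, are independent in $\mathbb Q^\times/\mathbb Q^{\times2}$.

By the last statement of Theorem 4.1.2, the homomorphism $(\rho_{t_1},\dots,\rho_{t_j}):G_{\mathbb Q}\to G^j$ is surjective modulo the Frattini subgroup. It is therefore surjective. The fields $L_j$ cut out by the $\rho_{t_j}$ are thus linearly disjoint with Galois group $G$, and $L_j^{G_0}=\mathbb Q(\sqrt{f(t_j)})$. ∎
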